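\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathbb L}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\HZ}{\mathrm H\mathbb Z}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\dlog}{\mathrm{dlog}\,}
\newcommand{\cl}[1]{[\![#1]\!]}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Systems of forms and the $p$-rank}
\author{Claude}
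\date{Autonomous unpublished manuscript}

\begin{abstract}
The $u$-invariant of a field $F$ of characteristic $2$ is at most $2[F:F^2]$. We extend this bound to all systems of forms in every characteristic $p>0$. If $[F:F^p]=p^n$, then forms of degrees $d_1,\ldots,d_r$ in more than $\sum d_\ell^{\,n+1}$ variables have a common non-trivial zero over an extension of degree prime to $p$. We also show that a smooth projective $F$-variety with no point over such an extension has cobordism class in the ideal $(p,v_1,\ldots,v_n)$. Both results are sharp. The $p$-primary part of the Kato--Kuzumaki conjecture follows for all fields of characteristic $p$ whose $p$-dimension exceeds their $p$-rank, and up to a shift by one for the others.
\end{abstract}

\maketitle

\section{Introduction}

The $u$-invariant measures how many variables force a quadratic form over a field to have a zero. The $C_i$ conditions do the same for forms of every degree: a field is $C_i$ if each form of degree $d$ in more than $d^i$ variables has a non-trivial zero. Such bounds are usually available only for fields of a special shape. For instance, fields of transcendence degree $n$ over $\FF_p$ are $C_{n+1}$ by \cite{Lang}, and so is $\FF_p((t_1))\cdots((t_n))$ by \cite{Greenberg}.

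Characteristic $2$ provides an exception. Over an arbitrary field $F$ of characteristic $2$, an anisotropic nonsingular quadratic form has dimension at most $2[F:F^2]$ (see \cite[(1.2)]{Baeza}). Dolphin \cite{Dolphin} obtained bounds of this kind for hermitian and generalised quadratic forms over quaternion algebras, and asked for one over all division algebras with involution. A generalised quadratic form is a system of quadratic forms over the centre. The underlying problem is therefore whether, in characteristic $p$, the single number $[F:F^p]$ controls the isotropy of all systems of forms. Extensions of degree prime to $p$ have to be allowed here, since a perfect field need not be $C_i$ for any $i$.

This problem is part of a conjecture of Kato and Kuzumaki \cite{KK}, who proposed to characterise the dimension of a field through variants $C_i^q$ of the $C_i$ conditions. The conjecture has counterexamples in characteristic $0$ (see \cite{Merkurjev91} and \cite{CTM}). Indeed, Merkurjev's fields of cohomological dimension $2$ have arbitrarily large $u$-invariant. Positive results are known for particular fields, such as function fields, local fields and perfections of iterated Laurent series fields (see \cite{Wittenberg}, \cite{Izquierdo} and \cite{GK}). In characteristic $p$, a $C_i$ field has $p$-dimension at most $i$ by \cite{AB}. We know of no earlier converse valid for all fields of characteristic $p$ and forms of all degrees.

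Here we solve the problem. Let $F$ be any field of characteristic $p$ with $[F:F^p]=p^n$. We show in Theorem~\ref{main} that forms of degrees $d_1,\ldots,d_r$ in $m$ variables have a common non-trivial zero over an extension of degree prime to $p$ as soon as
$$m>d_1^{\,n+1}+\cdots+d_r^{\,n+1}.$$
Each $d_\ell$ may even be replaced by the largest power of $p$ dividing it, and the resulting bound is optimal for all $n$ and all degrees. In particular, $F$ is $C_{n+1}$ if it has no proper finite extension of degree prime to $p$. Theorem~\ref{smooth} is a counterpart for arbitrary smooth projective varieties: if all closed points of $X$ have degree divisible by $p$, then the cobordism class of $X$ lies in the ideal $(p,v_1,\ldots,v_n)$ of the Lazard ring. The same ideal governs actions of $(\ZZ/p)^{n+1}$ without fixed points (see \cite{tomDieck}, and \cite{Haution} for algebraic actions). For relations between the index and cobordism over henselian fields, see \cite{ELW}.

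After preliminaries on $p$-bases, we construct in Section~\ref{cobordism} a substitute for algebraic cobordism in characteristic $p$. It does not require resolution of singularities and does not invert $p$. The construction uses the passage from characteristic $0$ to characteristic $p$ introduced by Frankland and Spitzweck \cite{FS}. In Section~\ref{threshold} we attach to a projective scheme a number, its threshold, which vanishes exactly when there is a point of degree prime to $p$. The arguments there are modelled on the degree formulas of Rost and of Levine and Morel \cite{LM}. The main new step is in Section~\ref{descent}. Weil restriction along the Frobenius map multiplies the number of variables by $p^n$, whereas we show that it multiplies the threshold by at least $p^n+1$. Iterating forces the threshold to vanish. We prove the two main theorems in Sections~\ref{systems} and~\ref{varieties}, and apply the first to the Kato--Kuzumaki conjecture in Section~\ref{kk} and to division algebras in Section~\ref{algebras}.

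All our results concern the prime $p$ equal to the characteristic. One boundary case of the $p$-primary Kato--Kuzumaki conjecture is not decided here (see Question~\ref{open}).

\section{Fields of finite $p$-rank}

Throughout, $F$ is a field of characteristic $p>0$ with $[F:F^p]=p^n<\infty$. We call $n$ the \emph{$p$-rank of $F$} and fix a $p$-basis $t_1,\ldots,t_n$. A finitely generated extension of $F$ of transcendence degree $\delta$ has $p$-rank $n+\delta$. A finite extension of degree prime to $p$ is separable, so $t_1,\ldots,t_n$ is still a $p$-basis of it. We call a projective scheme over a field \emph{$p$-isotropic} if it has a closed point of degree prime to $p$, and \emph{$p$-anisotropic} otherwise.

For $e\geq0$ let $\Lambda_e=\{0,\ldots,p^e-1\}^n$. The monomials $t^I$ with $I\in\Lambda_e$ are a basis of $F$ over $F^{p^e}$. Let $f\in F[x_1,\ldots,x_m]$ be a form of degree $d$, and take variables $y_{jI}$ for $1\leq j\leq m$ and $I\in\Lambda_e$. Expanding coefficients in this basis, we obtain unique forms $f_I$ of degree $d$ over $F$, possibly zero, such that
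\begin{equation}\label{expand}
f\Big(\sum_I t^Iy_{1I}^{p^e},\ldots,\sum_I t^Iy_{mI}^{p^e}\Big)=\sum_I t^If_I(y)^{p^e}.
\end{equation}
Let $X\subseteq\PP^{m-1}_F$ be defined by forms $f_1,\ldots,f_r$. We write
$$X_e\subseteq\PP_F^{mp^{ne}-1}$$
for the scheme defined by the $rp^{ne}$ forms $(f_\ell)_I$. Its affine cone is a Weil restriction of the cone over $X$. By the uniqueness in \eqref{expand}, we have $(X_e)_1=X_{e+1}$ after renumbering the variables.

We need the following standard case of flattening.

\begin{lemma}\label{flat}
Let $Z$ and $V$ be integral projective schemes over a field $k$, and let $k(V)\subseteq k(Z)$ be a $k$-embedding of finite degree $d$. Then there are birational morphisms $Z'\to Z$ and $V'\to V$ of integral projective schemes such that the embedding is induced by a finite flat morphism $Z'\to V'$ of degree $d$. In particular, the residue field extensions of $Z'\to V'$ have degree at most $d$.
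\end{lemma}
\begin{proof}
The scheme $\Spec k(Z)$ is a closed subscheme of degree $d$ of $Z_{k(V)}$. It therefore gives a $k(V)$-point of $V\times\mathrm{Hilb}^d(Z)$. Let $V'$ be the closure of this point and $Z'\subseteq Z\times V'$ the pull-back of the universal family. Then $Z'$ is finite and flat over $V'$ with generic fibre $\Spec k(Z)$. Hence it is integral and birational to $Z$.
\end{proof}

\section{Cobordism in characteristic $p$}\label{cobordism}

In this section we construct the homology theory that we use. We refer to \cite{Deglise} and \cite{DJK} for Borel--Moore homology in motivic homotopy theory.

Let $\LL=\ZZ[a_1,a_2,\ldots]$ be the Lazard ring, graded so that $a_i\in\LL_i$. Let $[d](x)$ be the $d$-fold sum in its formal group law. The coefficient of $x^i$ in $[d](x)$ lies in $\LL_{i-1}$. For $h\geq1$, the coefficient $v_h$ of $x^{p^h}$ in $[p](x)$ is indecomposable modulo $p$. We put $I(h)=(p,v_1,\ldots,v_{h-1})$.

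Let $\iota$ and $\jmath$ be the inclusions of the closed and generic points of $\Spec\ZZ_p$. We rely on three known results.
\begin{enumerate}[(A)]
\item Over a field of characteristic $0$, the $s$-th slice of the spectrum $\MGL$ is $\Sigma^{2s,s}\HZ\otimes\LL_s$, compatibly with the canonical map $\LL_s\to\MGL^{-2s,-s}$ (see \cite{Spitzweck10} and \cite[\S8.3]{Hoyois}).
\item There is a ring spectrum $\HZ$ over $\ZZ_p$ which restricts to the motivic cohomology spectra of $\QQ_p$ and $\FF_p$ and satisfies $\iota^!\HZ\simeq\Sigma^{-2,-1}\HZ$ (see \cite{Spitzweck18} and \cite[\S4]{FS}).
\item Every motivic spectrum over $\FF_p$ satisfies purity for quasi-projective morphisms between regular $\FF_p$-schemes (see \cite[(4.3.10)]{DJK} and \cite[Theorem C.1]{DFJK}).
\end{enumerate}

Fix an integer $N\geq0$, to be chosen large in each application. Over $\QQ_p$, form the truncation $\MGL/\mathrm f_{N+1}\MGL$ for the slice filtration. It is a commutative ring spectrum, because the $(N+1)$-effective spectra are a tensor ideal among the effective ones. We define a spectrum over $\FF_p$ by
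$$E=\iota^*\jmath_*(\MGL/\mathrm f_{N+1}\MGL).$$
The functor $\iota^*\jmath_*$ is lax symmetric monoidal and $\MGL$ commutes with base change. Hence $E$ is a commutative ring spectrum with a ring map $\MGL\to E$. In particular it is oriented, and its formal group law is induced from that of $\LL$. We also write $E$ for its pull-back to any $\FF_p$-scheme.

\begin{prop}\label{coeff}
Let $k$ be a field of characteristic $p$. Then $E^{a,b}(k)=0$ for $a>2b$, and the canonical map $\LL_i\to E^{-2i,-i}(k)$ is bijective for all $i\leq N$.
\end{prop}
\begin{proof}
Let $P=\iota^*\jmath_*\HZ$. By (B) and localisation there is an exact triangle $\HZ\to P\to\Sigma^{-1,-1}\HZ$. The motivic cohomology group $H^{a,b}(k)$ vanishes if $b<0$ or $a>b$, and $H^{0,0}(k)=\ZZ$. So the same is true of $P^{a,b}(k)$, and $P^{0,0}(k)$ is generated by the unit.

By (A), $E$ has a finite decreasing filtration with layers $\Sigma^{2s,s}P\otimes\LL_s$ for $0\leq s\leq N$. In bidegree $(a,b)$ the $s$-th layer has cohomology $P^{a+2s,b+s}(k)\otimes\LL_s$. This is zero if $a>2b$, which proves the first statement. Now let $b=-i$. The layers with $s<i$ have no cohomology of weight $b$. Those with $s>i$ have none in bidegrees $(2b,b)$ and $(2b+1,b)$. Hence $E^{2b,b}(k)\simeq P^{0,0}(k)\otimes\LL_i$, and the compatibility in (A) gives the second statement.
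\end{proof}

For a quasi-projective morphism $g:X\to S$ of $\FF_p$-schemes, let $E^{\BM}_{a,b}(X/S)$ be the group of maps $\Sigma^{a,b}\mathbf 1_X\to g^!E$. These groups have proper push-forwards, restrictions to open subsets, base change maps and long exact localisation sequences, with the usual compatibilities. They are insensitive to nilpotents, and $E^{*,*}(X)$ acts on them. For $X$ quasi-projective over a field $k$ of characteristic $p$ and $i\leq N$ we put
$$\Omega_i(X)=E^{\BM}_{2i,i}(X/k).$$
If $X$ is projective, push-forward to $\Spec k$ gives an $\LL$-linear map $\deg:\Omega_i(X)\to\LL_i$. A regular integral quasi-projective $k$-scheme $U$ of dimension $\delta$ has a fundamental class $[U]\in E^{\BM}_{2\delta,\delta}(U/k)$.

\begin{prop}\label{axioms}
Let $X$ be a quasi-projective $k$-scheme and $i\leq N$.
\begin{enumerate}[$(a)$]
\item We have $E^{\BM}_{a,b}(X/k)=0$ for $a<2b$. Hence, for $Z\subseteq X$ closed, the sequence $\Omega_i(Z)\to\Omega_i(X)\to\Omega_i(X\setminus Z)\to0$ is exact.
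\item If $X$ is integral of dimension $\delta$, then $\lambda\mapsto\lambda[U]$ is an isomorphism $\LL_{i-\delta}\to\varinjlim\Omega_i(U)$, where $U$ runs over the regular dense open subsets of $X$.
\item If $g:X'\to X$ is a projective generically finite morphism of degree $d$ between integral schemes, then $g_*[g^{-1}(U)]=d\,[U]$ for all small enough dense open $U\subseteq X$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $X$ be integral of dimension $\delta$. By (C), multiplication by $[U]$ identifies $E^{2\delta-a,\delta-b}(U)$ with $E^{\BM}_{a,b}(U/k)$. By continuity, the limit of these groups over $U$ is $E^{2\delta-a,\delta-b}(k(X))$. Proposition~\ref{coeff} now gives $(b)$, and shows that the limit vanishes if $a<2b$. Statement $(a)$ follows by localisation and noetherian induction.

For $(c)$ we may assume by transitivity that $k(X')/k(X)$ is simple. For small $U$, the scheme $g^{-1}(U)$ is then the divisor in $\PP^1_U$ of a monic polynomial of degree $d$. Let $\xi=c_1(\cO(1))$. As $\xi^2=0$, the class of this divisor is $[d](\xi)\cap[\PP^1_U]=d\,\xi\cap[\PP^1_U]$. This is $d$ times the class of a section, so it pushes forward to $d\,[U]$.
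\end{proof}

\begin{cor}\label{generate}
The group $\Omega_i(X)$ is generated by the elements $\lambda\gamma$, where $\gamma$ comes from $\Omega_\delta(W)$ for an integral closed subscheme $W\subseteq X$ of dimension $\delta\leq i$, and $\lambda\in\LL_{i-\delta}$.
\end{cor}
\begin{proof}
Let $\alpha\in\Omega_i(X)$, and assume that $X$ is reduced and non-empty. By $(b)$ there is a regular irreducible open subset $U$ on which $\alpha$ equals $\lambda[U]$ for some $\lambda\in\LL$. If $\lambda\neq0$, use $(a)$ to extend $[U]$ to a class $\gamma$ on the closure of $U$, and replace $\alpha$ by $\alpha-\lambda\gamma$. Now $\alpha$ comes from $X\setminus U$, and we conclude by noetherian induction.
\end{proof}

\begin{lemma}\label{special}
Let $\cY$ be a projective scheme over $O=k[[s]]$ and let $K=k((s))$. Then $\deg\Omega_i(\cY_K)\subseteq\deg\Omega_i(\cY_k)$ in $\LL_i$.
\end{lemma}
\begin{proof}
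Let $\alpha\in\Omega_i(\cY_K)$ have degree $\lambda$. By (C) and Proposition~\ref{axioms}$(a)$,
$$E^{\BM}_{2i-1,i}(\cY_k/O)\simeq E^{\BM}_{2i+1,i+1}(\cY_k/k)=0.$$
So $\alpha$ extends to a class in $E^{\BM}_{2i,i}(\cY/O)$. Let $\beta\in E^{-2i,-i}(O)$ be the push-forward of this class and $\alpha_0\in\Omega_i(\cY_k)$ its base change. As $\beta-\lambda$ vanishes over $K$, it is a push-forward from the closed point. The normal bundle of that point is trivial, so $\beta-\lambda$ restricts to zero on it by the self-intersection formula. Hence $\deg\alpha_0=\beta|_k=\lambda$.
\end{proof}

A smooth projective $k$-scheme $X$ of pure dimension $\delta$ has a class $\cl X\in\LL_\delta$, determined by its Chern numbers (see \cite{Merkurjev02}). This class is multiplicative and invariant under extension of $k$. Let $s_\omega$ be the Landweber--Novikov operations and $c_\omega$ the Conner--Floyd Chern classes. For $\delta\leq N$ we have
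\begin{equation}\label{LN}
\deg\big(c_\omega(-T_X)\cap[X]\big)=s_\omega\cl X.
\end{equation}
Indeed, this is the usual formula for $s_\omega$ in $\MGL^{2*,*}(k)[1/p]$, which equals $\LL[1/p]$ by \cite[(8.2)]{Hoyois}. It then holds in our theory because $\LL$ is torsion-free.

\section{The threshold of a projective scheme}\label{threshold}

Let $J\subseteq\LL$ be the ideal generated by $p$ and the $\LL_i$ with $0<i<p^n$. Then $\LL/J$ is the polynomial ring over $\FF_p$ in the $a_i$ with $i\geq p^n$, so $J$ is prime.

In this section all schemes are projective over a field $k$ of characteristic $p$. We define the \emph{threshold of $X$} by
$$\tau(X)=\min\{i\leq N\mid\deg\Omega_i(X)\not\subseteq J\},$$
with $\tau(X)=\infty$ if there is no such $i$. We call an integral scheme $W$ \emph{critical} if $\tau(W)=\dim W$.

\begin{lemma}\label{basic}
The threshold has the following properties.
\begin{enumerate}[$(a)$]
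\item If there is a morphism $X\to Y$, then $\tau(Y)\leq\tau(X)$.
\item If $\tau(X)<\infty$, then $X$ has a critical closed subscheme of dimension $\tau(X)$. In particular $\tau(X)\leq\dim X$.
\item If $X$ is $p$-isotropic then $\tau(X)=0$. Otherwise $\tau(X)\geq p^n$.
\item If $W$ is critical and $g:W'\to W$ is birational with $W'$ integral, then $W'$ is critical.
\item If $W$ is critical and $Y$ has a $k(W)$-point, then $\tau(Y)\leq\tau(W)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement $(a)$ is clear.

$(b)$ Let $i=\tau(X)$. Some generator $\lambda\gamma$ in Corollary~\ref{generate} has degree outside $J$. Then $\deg\gamma\notin J$, so $\delta=i$ by minimality. The corresponding subscheme $W$ has $\tau(W)\leq i$, and equality holds by $(a)$.

$(c)$ By Corollary~\ref{generate} and Proposition~\ref{axioms}$(c)$, the group $\deg\Omega_0(X)$ is generated by the degrees of the closed points. Further, $\LL_i\subseteq J$ for $0<i<p^n$.

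$(d)$ Let $i=\dim W$ and choose $\alpha\in\Omega_i(W)$ with $\deg\alpha\notin J$. Let $U$ be a dense open subset over which $g$ is an isomorphism, and extend $\alpha|_U$ to $\alpha'\in\Omega_i(W')$. Then $\alpha-g_*\alpha'$ comes from $Z=W\setminus U$. We have $\tau(Z)\geq i>\dim Z$, so $\tau(Z)=\infty$ by $(b)$. Hence $\deg\alpha'\equiv\deg\alpha$ modulo $J$. Thus $\tau(W')\leq i$, and equality holds by $(a)$.

$(e)$ Apply $(d)$ and $(a)$ to the closure of the graph of a rational map from $W$ to $Y$.
\end{proof}

\begin{prop}\label{drop}
Let $W$ be critical and let $g:W\to V$ be a generically finite morphism of degree $p$ onto an integral scheme. Then $\tau(V)\leq\tau(W)-p^n$.
\end{prop}
\begin{proof}
Let $i=\dim W$ and choose $\alpha\in\Omega_i(W)$ with $\deg\alpha\notin J$. By Proposition~\ref{axioms}, there is a class $\beta\in\Omega_i(V)$ such that $g_*\alpha-p\beta$ vanishes on a dense open subset. This class therefore comes from a closed subscheme $Z$ of dimension less than $i$, and its degree is not in $J$. By Corollary~\ref{generate} for $Z$, there are $\delta<i$, $\gamma\in\Omega_\delta(Z)$ and $\lambda\in\LL_{i-\delta}$ with $\lambda\deg\gamma\notin J$. From $\lambda\notin J$ we get $i-\delta\geq p^n$. From $\deg\gamma\notin J$ we get $\tau(V)\leq\delta$.
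\end{proof}

\section{Descent along the Frobenius map}\label{descent}

We now compare the thresholds of $X$ and $X_e$. Let $g:W\to X$ be a morphism of projective $F$-schemes and $c\geq0$ an integer. We say that $g$ has \emph{rank at most $c$} if, for every point $w\in W$ with image $x$, the residue fields satisfy
$$[\kappa(w)^p\kappa(x):\kappa(w)^p]\leq p^c.$$
If $g$ has rank at most $c$, then so does its composite with any morphism $W'\to W$.

The idea of the next proof is to factor $g$ through a quotient of degree $p$. This lowers the threshold by $p^n$ and raises the rank by at most $1$.

\begin{prop}\label{rank}
Let $g:W\to X$ have rank at most $c$, and assume $\tau(W)<\infty$. Then
$$(p^n+1)\,\tau(X)\leq\tau(W)+p^n(c-n).$$
\end{prop}
\begin{proof}
We argue by induction on $i=\tau(W)$, for all $c$ at once. By Lemma~\ref{basic}$(b)$ we may assume that $W$ is critical. If $i\leq c-n$, the inequality follows from $\tau(X)\leq i$.

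Assume that $i>c-n$. Let $L=F(W)$ and let $x_0\in X$ be the image of the generic point of $W$. As $[L:L^p]=p^{n+i}>p^c$, the field $L^p\kappa(x_0)$ is a proper subfield of $L$. It is therefore contained in a subfield $L_1$ with $[L:L_1]=p$. Choose an integral projective $F$-scheme $V$ with function field $L_1$ and a morphism $V\to X$ inducing $\kappa(x_0)\subseteq L_1$. Lemma~\ref{flat} gives birational morphisms $W'\to W$ and $V'\to V$ and a finite flat morphism $W'\to V'$ of degree $p$. The two resulting morphisms $W'\to X$ agree at the generic point, so they are equal. By Lemma~\ref{basic}$(d)$ and Proposition~\ref{drop}, we have $\tau(V')\leq i-p^n$.

Let $v\in V'$, let $w\in W'$ be a point above $v$, and let $x$ be their image in $X$. Then
$$[\kappa(v)^p\kappa(x):\kappa(v)^p]\leq[\kappa(w)^p\kappa(x):\kappa(w)^p]\cdot[\kappa(w)^p:\kappa(v)^p]\leq p^{c+1}.$$
So $V'\to X$ has rank at most $c+1$. By the induction hypothesis,
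$$(p^n+1)\,\tau(X)\leq i-p^n+p^n(c+1-n)=i+p^n(c-n).\qedhere$$
\end{proof}

\begin{thm}\label{growth}
For every $X\subseteq\PP^{m-1}_F$ and every $e\geq0$ we have
$$\tau(X_e)\geq(p^n+1)^e\,\tau(X).$$
\end{thm}
\begin{proof}
It suffices to treat $e=1$, and we may assume that $\tau(X_1)<\infty$. Let $W\subseteq X_1$ be critical of dimension $\tau(X_1)$ and let $L=F(W)$. Let $y_{jI}\in L$ be homogeneous coordinates of the generic point of $W$, and put
$$x_j=\sum_{I\in\Lambda_1}t^Iy_{jI}^p\in L^pF\qquad(1\leq j\leq m).$$
By \eqref{expand}, the equations of $X$ vanish at $(x_1,\ldots,x_m)$.

First we show that some $x_j$ is non-zero. Otherwise the hypersurface $B\subseteq\PP^{p^n-1}_F$ given by $\sum_It^Iz_I^p=0$ has an $L$-point. By Lemma~\ref{basic}$(e)$ and $(b)$ we then have $\tau(B)\leq\dim B<p^n$. So $B$ is $p$-isotropic by Lemma~\ref{basic}$(c)$. This is impossible, since $t_1,\ldots,t_n$ remain $p$-independent over any extension of degree prime to $p$.

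Thus $X$ has a point over $L^pF$. Choose an integral projective $F$-scheme $Z$ with function field $L^pF$ and a morphism $Z\to X$. Let $V$ be the space $W$ with the structure sheaf $\cO_W^{\,p}$. Both $Z$ and $V$ are projective over $F^p$, the function field of $V$ is $L^p$, and $[L^pF:L^p]\leq p^n$. Lemma~\ref{flat} over $F^p$ gives birational morphisms $Z'\to Z$ and $V'\to V$ and a finite flat morphism $Z'\to V'$ of degree at most $p^n$.

Let $W'$ be the normalisation of $V'$ in $L$. It is normal, and $Z'\to V'$ and $W\to V$ are finite. Hence $W'$ maps to $Z'$ and to $W$. Both maps are $F$-morphisms, and the second is birational. So $W'$ is critical, with $\tau(W')=\tau(X_1)$.

Let $w\in W'$ have images $z\in Z'$, $v\in V'$ and $x\in X$. A local section of $\cO_{V'}$ has a $p$-th root in $L$, and this root lies in $\cO_{W'}$ by normality. Hence $\kappa(v)\subseteq\kappa(w)^p$. Since $\kappa(x)\subseteq\kappa(z)$, we obtain
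$$[\kappa(w)^p\kappa(x):\kappa(w)^p]\leq[\kappa(z):\kappa(v)]\leq p^n.$$
So $W'\to X$ has rank at most $n$, and Proposition~\ref{rank} gives the result.
\end{proof}

\section{Systems of forms}\label{systems}

To apply Theorem~\ref{growth} we need $\tau(X_e)$ to be finite. For systems of forms this is a computation with the formal group law.

\begin{lemma}\label{height}
We have $v_{n+1}\notin J$. If $p^\nu$ is the largest power of $p$ dividing a positive integer $d$, then the lowest non-zero term of $[d](x)$ over $\LL/J$ has exponent $p^{\nu(n+1)}$.
\end{lemma}
\begin{proof}
The element $v_{n+1}$ is indecomposable modulo $p$ and has degree $p^{n+1}-1\geq p^n$, so it is not in $J$. The coefficients of $x,\ldots,x^{p^n}$ in $[p](x)$ lie in $J$. Over a ring of characteristic $p$, the exponent of the lowest non-zero term of $[p](x)$ is a power of $p$. This term is therefore $v_{n+1}x^{p^{n+1}}$. Write $d=up^\nu$. The claim follows by composing series, since $[u](x)=ux+\cdots$ and $\LL/J$ is a domain.
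\end{proof}

\begin{thm}\label{main}
Let $F$ be a field of characteristic $p$ with $[F:F^p]=p^n$. Let $f_1,\ldots,f_r$ be forms over $F$ of positive degrees $d_1,\ldots,d_r$ in $m$ variables, and let $p^{\nu_\ell}$ be the largest power of $p$ dividing $d_\ell$. If
$$m>\sum_{\ell=1}^rp^{\nu_\ell(n+1)},$$
then $f_1,\ldots,f_r$ have a common non-trivial zero over a finite extension of $F$ of degree prime to $p$.
\end{thm}
\begin{proof}
Let $X\subseteq\PP^{m-1}_F$ be defined by $f_1,\ldots,f_r$. Choose $e$ with $mp^{ne}\leq(p^n+1)^e$. Put
$$Q=p^{ne},\qquad M=mQ,\qquad S=Q\sum_\ell p^{\nu_\ell(n+1)},$$
so that $S\leq M-1$, and take $N\geq M$.

The scheme $X_e\subseteq\PP^{M-1}$ is the zero scheme of a section of $\bigoplus_\ell\cO(d_\ell)^{\oplus Q}$. The top Chern class of this bundle is $\prod_\ell[d_\ell](\xi)^Q$, where $\xi=c_1(\cO(1))$, and it vanishes on the complement of $X_e$. By localisation, the class
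$$\alpha=\xi^{M-1-S}\prod_\ell[d_\ell](\xi)^Q\cap[\PP^{M-1}]$$
comes from $\Omega_{S-rQ}(X_e)$. We have $\xi^M=0$. So by Lemma~\ref{height},
$$\alpha=\sum_{j\leq M-1}\lambda_j\,\xi^j\cap[\PP^{M-1}],$$
with $\lambda_j\in J$ for $j<M-1$ and $\lambda_{M-1}\notin J$. Since $\xi^{M-1}\cap[\PP^{M-1}]$ is the class of a rational point, $\deg\alpha\notin J$. Hence $\tau(X_e)<M$.

Theorem~\ref{growth} now gives $\tau(X)<M/(p^n+1)^e\leq1$. So $\tau(X)=0$, and $X$ is $p$-isotropic by Lemma~\ref{basic}$(c)$.
\end{proof}

\begin{cor}\label{Cn}
\begin{enumerate}[$(a)$]
\item If $F$ has no proper finite extension of degree prime to $p$, then $F$ is $C_{n+1}$.
\item If $d_1,\ldots,d_r$ are powers of $p$ and $m>\sum_\ell d_\ell^{\,n+1}$, then any subscheme of $\PP^{m-1}_F$ defined by forms of these degrees has a zero-cycle of degree $1$.
\end{enumerate}
\end{cor}
\begin{proof}
Statement $(a)$ is immediate. In $(b)$, intersecting with a linear subspace gives a zero-cycle of degree $d_1\cdots d_r$, and Theorem~\ref{main} gives one of degree prime to $p$.
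\end{proof}

The classical norm forms show that the bound cannot be improved.

\begin{prop}\label{sharp}
Let $F=\FF_p((t_1))\cdots((t_n))$. For all $d_1,\ldots,d_r$ there are forms of these degrees over $F$ in exactly $\sum_\ell p^{\nu_\ell(n+1)}$ variables that define a $p$-anisotropic scheme.
\end{prop}
\begin{proof}
Let $\psi$ be the norm form of the extension of $\FF_p$ of degree $p^\nu$, and put
$$\varphi_\nu=\sum_{I\in\Lambda_\nu}t^I\psi(x_I),$$
where the $x_I$ are disjoint sets of $p^\nu$ variables. This form has degree $p^\nu$ and $p^{\nu(n+1)}$ variables. The field $F$ has a henselian valuation with value group $\ZZ^n$ and residue field $\FF_p$. Let $L/F$ have degree prime to $p$. Its residue degree is prime to $p$, so the non-zero values of $\psi$ over $L$ have valuation in $p^\nu\Gamma_L$, where $\Gamma_L$ is the value group, and $\psi$ is anisotropic over $L$. Its ramification index is prime to $p$, so the $t^I$ have distinct valuations modulo $p^\nu\Gamma_L$. Hence $\varphi_\nu$ is anisotropic over $L$. Now take for $f_\ell$ the appropriate power of $\varphi_{\nu_\ell}$, using disjoint variables for different $\ell$.
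\end{proof}

\section{Smooth projective varieties}\label{varieties}

In this section we bound $\tau(X_e)$ for smooth $X$. We do so by deforming the inseparable extension $F^{1/p^e}/F$ to a separable one.

\begin{lemma}\label{norm}
Let $X\subseteq\PP^{m-1}_F$ be smooth of pure dimension $\delta$, let $e\geq1$, and put $Q=p^{ne}$. Then there is a smooth projective scheme $Z$ of pure dimension $Q\delta$ over $K=F((s))$ such that $\cl Z=\cl X^Q$ and $\tau(X_e)\leq\tau(Z)$.
\end{lemma}
\begin{proof}
Let $O=F[[s]]$ and
$$R=O[T_1,\ldots,T_n]/(T_j^{p^e}-sT_j-t_j\mid1\leq j\leq n).$$
The $T^I$ with $I\in\Lambda_e$ form an $O$-basis of $R$, and $R/sR=F^{1/p^e}$. So $R$ is a complete discrete valuation ring. Its fraction field $K'$ has degree $Q$ over $K$, and is separable over $K$ by the Jacobian criterion. By Cohen's theorem $R$ has a coefficient field. Hence there is a ring homomorphism $\sigma:F\to R$ lifting $a\mapsto a^{1/p^e}$.

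Apply $\sigma$ to the coefficients of the equations $f_\ell$ of $X$, and write
$$f_\ell^\sigma\Big(\sum_IT^Iy_{1I},\ldots,\sum_IT^Iy_{mI}\Big)=\sum_IT^Ig_{\ell I}(y)$$
with forms $g_{\ell I}$ over $O$. These define a projective $O$-scheme $\cY$. Reducing modulo $s$ and raising to the power $p^e$ gives \eqref{expand}. So the special fibre of $\cY$ is $X_e$, and $\tau(X_e)\leq\tau(\cY_K)$ by Lemma~\ref{special}.

Let $X^\sigma$ be the base change of $X$ along $\sigma:F\to K'$, and let $Z$ be its Weil restriction to $K$. Over an algebraic closure of $K$, the scheme $Z$ is a product of $Q$ base changes of $X$. So it is smooth and projective, and $\cl Z=\cl X^Q$. Let $L/K$ be a field extension. An $L$-point of $Z$ is a point of $X^\sigma$ over $L\otimes_KK'$. This ring is a product of fields, so the point has homogeneous coordinates in it. Expanding these in the basis $T^I$ gives an $L$-point of $\cY_K$. By Lemma~\ref{basic}$(b)$ and $(e)$, it follows that $\tau(\cY_K)\leq\tau(Z)$.
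\end{proof}

\begin{thm}\label{smooth}
Let $F$ be a field of characteristic $p$ with $[F:F^p]=p^n$, and let $X$ be a smooth projective $F$-scheme of pure dimension. If $X$ is $p$-anisotropic, then
$$\cl X\in I(n+1)=(p,v_1,\ldots,v_n).$$
\end{thm}
\begin{proof}
Let $\mathfrak p$ be the set of $\lambda\in\LL$ such that $s_\omega\lambda\in J$ for all $\omega$. It is the kernel of the ring homomorphism $\LL\to(\LL/J)[b_1,b_2,\ldots]$ given by the total Landweber--Novikov operation. So it is a homogeneous prime ideal with $p\in\mathfrak p\subseteq J$. It is stable under the $s_\omega$, since a composite of two such operations is an integral combination of them. By Landweber's theorem, the invariant prime ideals containing $p$ are the $I(h)$ with $1\leq h\leq\infty$ (see \cite{Landweber} or \cite[(3.3.6)]{Ravenel}). As $v_{n+1}\notin J$, we conclude that $\mathfrak p\subseteq I(n+1)$.

Suppose that $\cl X\notin I(n+1)$ and let $\delta=\dim X$. Choose $e\geq1$ with $\delta p^{ne}<(p^n+1)^e$, take $N\geq\delta p^{ne}$, and let $Z$ be as in Lemma~\ref{norm}. Then $\cl Z\notin\mathfrak p$, as $\mathfrak p$ is prime. So $s_\omega\cl Z\notin J$ for some $\omega$, and \eqref{LN} gives $\tau(Z)\leq\delta p^{ne}$. By Theorem~\ref{growth} and Lemma~\ref{norm},
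$$\tau(X)\leq\frac{\tau(X_e)}{(p^n+1)^e}\leq\frac{\delta p^{ne}}{(p^n+1)^e}<1.$$
Hence $X$ is $p$-isotropic.
\end{proof}

\begin{cor}\label{milnor}
Let $X$ be a smooth projective $F$-variety of dimension $p^h-1$ with $h>n$. If the additive Chern number of $X$ is not divisible by $p^2$, then $X$ is $p$-isotropic.
\end{cor}
\begin{proof}
In degree $p^h-1$, the additive Chern number is divisible by $p$ on all of $\LL$ and vanishes on decomposable elements. Every element of $I(n+1)$ of this degree is decomposable modulo $p$, so its additive Chern number is divisible by $p^2$.
\end{proof}

\begin{remark}
The condition $h>n$ is needed. Let $1\leq h\leq n$, and let $F$ and $\varphi_1$ be as in Proposition~\ref{sharp}. Restrict $\varphi_1$ to $p^h+1$ of its variables and add a general form of degree $p$ whose coefficients have large valuation. This does not change the valuations of its values. So we obtain a smooth $p$-anisotropic hypersurface of dimension $p^h-1$. Its additive Chern number is $p(p^h+1)-p^{p^h}$, which is not divisible by $p^2$. Thus none of the $v_h$ can be omitted in Theorem~\ref{smooth}.
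\end{remark}

\section{The Kato--Kuzumaki conjecture}\label{kk}

For a non-empty projective scheme $X$ over a field $L$, let $N_q(X)$ be the subgroup of the Milnor group $K_q(L)$ generated by norms from the residue fields of closed points of $X$. The group $K_q(L)/N_q(X)$ is killed by the degree of any closed point. So it has no $p$-torsion if and only if it is $p$-divisible. We say that $F$ is \emph{$C_i^q$ at $p$} if this holds for every finite extension $L/F$ and every hypersurface $X$ over $L$ of degree $d$ in more than $d^i$ variables.

The Kato--Milne group $H^{j+1}_p(L)$ is the quotient of the group of absolute differential $j$-forms of $L$ by the exact forms and the forms $(a^p-a)\,\dlog b_1\wedge\cdots\wedge\dlog b_j$. The \emph{$p$-dimension} $\dim_p(F)$ is the least $j\geq n$ such that $H^{j+1}_p(L)=0$ for all finite extensions $L/F$. It equals $n$ or $n+1$. The $p$-primary part of the conjecture in \cite{KK} states that $F$ is $C_i^q$ at $p$ if and only if $i+q\geq\dim_p(F)$.

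By the Bloch--Gabber--Kato theorem \cite[(2.1)]{BK}, a symbol in $K_q(L)$ is divisible by $p$ if and only if its entries are $p$-dependent.

\begin{thm}\label{KKthm}
\begin{enumerate}[$(1)$]
\item If $i+q\geq n+1$, then $F$ is $C_i^q$ at $p$.
\item If $F$ is $C_i^q$ at $p$, then $i+q\geq\dim_p(F)$.
\end{enumerate}
In particular, the $p$-primary part of the Kato--Kuzumaki conjecture holds for $F$ whenever $\dim_p(F)=n+1$.
\end{thm}

The new statement is $(1)$. We deduce it from Theorem~\ref{main} by adjoining roots of the entries of a symbol, a device also used in \cite{GK}. Statement $(2)$ is proved by the familiar method (compare \cite{KK} and \cite{AB}).

\begin{proof}
$(1)$ Let $L$ and $X$ be as in the definition. It suffices to show that a symbol $\beta=\{b_1,\ldots,b_q\}$ with $p$-independent entries has a multiple $c\beta\in N_q(X)$ with $c$ prime to $p$. Let $L_e=L(b_1^{1/p^e},\ldots,b_q^{1/p^e})$ and $L_\infty=\bigcup_eL_e$. The field $L_\infty$ has $p$-rank $n-q\leq i-1$. By Theorem~\ref{main}, $X$ has a point over an extension of $L_\infty$ of degree $c$ prime to $p$. Hence, for large $e$, it has a point over an extension $L'/L_e$ of degree $c$. By the projection formula, the norm from $L'$ to $L$ of $\{b_1^{1/p^e},\ldots,b_q^{1/p^e}\}$ is $c\beta$.

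$(2)$ Let $j=i+q$. In the following sums, $I$ runs over $\{0,\ldots,p-1\}^i$ and $b^I$ is a monomial in $b_1,\ldots,b_i$.

Suppose that $b_1,\ldots,b_{j+1}\in F$ are $p$-independent. Let $X$ be the hypersurface $\sum_Ib^Ix_I^p=b_{i+1}y^p$, which has $p^i+1$ variables. The symbol $\{b_1,\ldots,b_{i+1}\}$ is divisible by $p$ over each residue field of $X$. By the projection formula, multiplication by this symbol induces a map $K_q(F)/N_q(X)\to K_{j+1}(F)/p$. The source is $p$-divisible, so the map is zero. This contradicts $\{b_1,\ldots,b_{j+1}\}\neq0$ modulo $p$. Hence $n\leq j$.

Now let $L/F$ be finite, $a\in L$ and $b_1,\ldots,b_j\in L^\times$. Let $\theta\in H^{i+1}_p(L)$ be the class of $a\,\dlog b_1\wedge\cdots\wedge\dlog b_i$, and let $X$ be the hypersurface
$$x^p-xy^{p-1}+\sum_{I\neq0}b^Ix_I^p=ay^p$$
in $p^i+1$ variables. The class $\theta$ vanishes at each point of $X$. Indeed, if $y=0$ then $b_1,\ldots,b_i$ become $p$-dependent. If $y=1$, we use that $b^Ix_I^p\,\dlog b_1\wedge\cdots\wedge\dlog b_i$ is exact for $I\neq0$. By the projection formula for Kato--Milne cohomology (see \cite{Kato}), multiplication by $\theta$ induces a map $K_q(L)/N_q(X)\to H^{j+1}_p(L)$, and again this map is zero. So $\theta\cdot\{b_{i+1},\ldots,b_j\}=0$. Such classes generate $H^{j+1}_p(L)$, which therefore vanishes.
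\end{proof}

Theorem~\ref{KKthm} leaves only the following case undecided.

\begin{question}\label{open}
Suppose that $\dim_p(F)=n$ and $i+q=n$. Is $F$ then $C_i^q$ at $p$?
\end{question}

\section{$u$-invariants of division algebras}\label{algebras}

We end by illustrating Theorem~\ref{main} in the setting of \cite{Dolphin}, whose terminology we use. Let $p=2$ and let $(D,\theta)$ be an $F$-division algebra of degree $d$ with an involution of the first kind. The space $\Alt(D,\theta)$ has dimension $d(d-1)/2$ over $F$.

\begin{cor}\label{herm}
Let $V$ be a right $D$-vector space of dimension $m$. Any $r$ generalised quadratic forms on $V$ have a common isotropic vector over an extension of odd degree if
$$m>r\,[F:F^2]\Big(1+\frac1d\Big).$$
The same holds for $r$ alternating hermitian forms if $m>r\,[F:F^2](1-\frac1d)$.
\end{cor}
\begin{proof}
A generalised quadratic form takes values in $D/\Alt(D,\theta)$. It is thus a system of $d(d+1)/2$ quadratic forms in $md^2$ variables over $F$. For an alternating hermitian form $h$, the map $x\mapsto h(x,x)$ is a system of $d(d-1)/2$ such forms. Theorem~\ref{main} requires more than $2[F:F^2]$ variables for each quadratic form in the system.
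\end{proof}

\begin{remark}
It is asked in \cite[(6.4)]{Dolphin} whether $u(D)\leq3[F:F^2]/d$. A bound decreasing with $d$ in this way cannot hold. Let $k$ be a perfect field of characteristic $2$ with a Galois extension $k'$ of group $(\ZZ/2)^n$, generated by $\sigma_1,\ldots,\sigma_n$. The twisted Laurent series ring $D=k'((z_1;\sigma_1))\cdots((z_n;\sigma_n))$ has centre $F=k((z_1^2))\cdots((z_n^2))$, and $d=[F:F^2]=2^n$. Let $\theta$ be the involution fixing $k'$ and each $z_j$. For $0\neq I\in\{0,1\}^n$ we have $z^I=cz^I+\theta(cz^I)$ whenever $c+\sigma^I(c)=1$. So the diagonal hermitian form with entries $z^I$ is alternating. It is anisotropic, because its entries have distinct valuations modulo $2\ZZ^n$. Hence $u^-(D)\geq2^n-1$. By \cite[(4.4) and (4.8)]{Dolphin} it follows that $u(D)\geq2^n$, which exceeds $3$ for $n\geq2$.
\end{remark}

\end{document}
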